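# Immersions into the unit ball with dimension-free curvature bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov asked whether the $n$-torus can be immersed in the unit ball of $\mathbb R^{2n}$ with normal curvature less than $\sqrt n$, the curvature of the Clifford torus. We prove that every closed $n$-manifold, $n\ge3$, immerses in the unit ball of $\mathbb R^{2n-1}$ with normal curvature bounded by an absolute constant. A dimension-free bound holds in every regular homotopy class once the codimension is proportional to $n$, and for tori this condition is necessary. The optimal constant $\sqrt3$ is reached within $\varepsilon$ in ambient dimension $O_\varepsilon(n)$. Previous constructions with bounded curvature required ambient dimension of order $n^2$.

## 1. Introduction

Let $B^N\subset\mathbb R^N$ be the closed unit ball. The *normal curvature* of an immersion $f$ is $\kappa(f)=\sup_{|u|=1}|\mathrm{II}(u,u)|$. For a closed smooth manifold $X$, put
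$$\mathcal C_N(X)=\inf\{\kappa(f): f\colon X\to B^N\text{ a smooth immersion}\}.$$
Following Gromov, let $\mathcal D(n,N)$ be the infimum, over smooth length-nondecreasing maps $\mathbb R^n\to B^N$, of the supremum of the curvatures of the images of straight lines.

The letters $C,c$ denote positive absolute constants, which may change from line to line. They never depend on a dimension or on a manifold.

### Previous results

Gromov [G1, G2] proved that every closed $n$-manifold immerses in $B^{20n^2}$ with curvature less than $\sqrt3$. Petrunin [P] proved that $\mathcal C_N(\mathbb T^n)\ge\sqrt{3n/(n+2)}$ for all $N$, so the constant $\sqrt3$ is optimal. Later work of Chodosh–Li [CL], Chow–Wan [CW] and Raffaelli [R1, R2] gives further sharp results when the codimension is unrestricted.

For smaller $N$, the best known upper bounds were Gromov's [G1, 1.1.A]:
$$\mathcal D(n,N)\le\sqrt{\tfrac{3n}{n+2}}+\frac{Cn}{\sqrt N}\quad(N\ge2n),\qquad \mathcal D(n,N)\le\frac{6n^{3/2}}{N-n}\quad(n<N<2n).$$
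The corresponding bounds for closed manifolds are derived from these. When the codimension is proportional to $n$ they give curvature of order $\sqrt n$, and they give bounded curvature only for $N\gtrsim n^2$. Gromov raised the following questions.

1. Does $\mathbb T^n$ immerse in $B^{2n}$ with curvature less than $\sqrt n$? Is $\mathcal D(n,2n)=\sqrt n$? See [G1, §§1.1, 5.6] and [G2, §2].
2. Is $\mathcal C_{10l}((S^2)^l)=o(\sqrt l)$? See [G1, §1].
3. What is the least curvature in a given regular homotopy class? See [G1, §1.1].
4. Does an immersion $\mathbb T^n\to B^N$ with curvature at most $\sqrt3$ require $N\gtrsim n^2$? See [G2, §2].

### New results

**Theorem 1.** *Let $X$ be a closed $n$-manifold and $f\colon X\to\mathbb R^N$ an immersion of codimension $k=N-n\ge2$. Then $f$ is regularly homotopic to an immersion $F\colon X\to B^N$ with*
$$\kappa(F)\le\exp\big(C(N/k)^4\big).$$
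*In particular, by Whitney's immersion theorem, $\mathcal C_{2n-1}(X)\le C$ for every closed $n$-manifold $X$ with $n\ge3$.*

**Theorem 2.** *If $0<\varepsilon\le1$ and $N\ge C\varepsilon^{-2}\log(2/\varepsilon)\,n$, then every closed $n$-manifold embeds in $B^N$ with normal curvature at most $\sqrt3+\varepsilon$.*

**Theorem 3.** *There is an absolute constant $\alpha$ such that, for all $n,k\ge2$,*
$$\sqrt{n/k}\ \le\ \mathcal C_{n+k}(\mathbb T^n)\ \le\ (2+n/k)^\alpha .$$
*The upper bound also holds for $\mathcal D(n,n+k)$, and for every closed $n$-manifold that immerses in $\mathbb R^{n+1}$, such as a product of spheres.*

The new part of Theorem 3 is the upper bound. Lower bounds of this kind go back to Gromov and Petrunin, and we include a short proof. Together the two bounds locate the threshold: $\mathcal C_{n+k}(\mathbb T^n)$ stays bounded if and only if $n/k$ does.

**Theorem 4.** *If an immersion $f\colon\mathbb T^n\to B^{n+k}$, $n\ge2$, induces a flat metric, then*
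$$\kappa(f)^2\ge\frac n{n+4}\Big(3+\frac{2n}k\Big).$$
*In particular, $\kappa(f)\le\sqrt3$ forces $k\ge n^2/6$.*

Theorem 3 settles Question 1 for all large $n$, and it settles Question 2. In both cases the quantity in question is bounded. Theorem 1 answers Question 3 up to a constant factor in proportional codimension, since $\kappa\ge1$ for every closed submanifold of the ball.

Theorem 4 answers Question 4 for flat tori only. We do not determine the growth rate of the curvature in fixed codimension, and we do not optimize constants.

### Method

Our starting point is Petrunin's averaging argument, in the form developed by Raffaelli [R1]. One integrates the Laplacian of a convex ambient function over the submanifold and inserts the result in the Gauss equation, averaged over directions. For a flat torus in $B^N$, this shows that the mean of $|\mathrm{II}(u,u)|^2$ is at least $3n/(n+2)$, with equality exactly when the torus is minimal in the boundary sphere.

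The Clifford torus is an equality case. Its curvature $\sqrt n$ is therefore caused only by an uneven distribution of $|\mathrm{II}(u,u)|$ over directions. The problem is to find how much codimension is needed to bring the maximum close to the mean.

In §2 we carry the averaging one moment further, which gives Theorem 4. In §3 we start from a flat model in Hilbert space with $|\mathrm{II}(u,u)|^2\equiv3$ and project it randomly. Concentration of measure keeps all directions close to the mean, except at a sparse set of points. We avoid that set by passing to a nearly flat graph. This removes the dependence on volume that is usual for random projections of manifolds [BW]. Sections 4 and 5 then lower the codimension.

Random projection of the Gaussian kernel embedding is familiar in metric dimension reduction; see [GK]. Our treatment of the sparse set follows Gács's hierarchy of errors [Ga] and the tree counting used in percolation [RS, Ra]. Sections 4 and 5 build on Nash's twist [N] and on Gromov's rolled bands and overtwisted immersions [G1].

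### Two elementary facts

Norms of linear and multilinear maps are operator norms unless marked HS (Hilbert–Schmidt). By polarization, the norm of a symmetric bilinear map equals its supremum on the diagonal. For symmetric trilinear maps the two agree up to an absolute factor.

Let $g$ be any metric on $X$. The vector $\mathrm{II}(\gamma',\gamma')$ is the normal part of $(f\circ\gamma)''$. Hence, if $|(f\circ\gamma)'|\ge a>0$ and $|(f\circ\gamma)''|\le b$ for all unit-speed $g$-geodesics $\gamma$, then $f$ is an immersion and
$$\kappa(f)\le b/a^2.\tag{1}$$

Suppose next that $\Psi\colon\mathbb R^m\to B^N$ satisfies $1\le|\partial_u\Psi|\le L$ and $|\partial_u^2\Psi|\le b$ for all unit $u$. If $f\colon X\to\mathbb R^m$ is an immersion of a closed manifold, then (1) gives Gromov's scaling estimate
$$\kappa(\Psi\circ\lambda f)\le b+L\kappa(f)/\lambda\qquad(\lambda>0).\tag{2}$$

## 2. Averaging and the lower bounds

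**Lemma 5.** *Every immersion $f\colon\mathbb T^n\to B^N$, $n\ge2$, has a point where $|\mathrm{II}|_{HS}\ge n$.*

*Proof.* For the induced metric there is a smooth $v>0$ with
$$\int v^2=1,\qquad\int\big(4|\nabla v|^2+\mathrm{Sc}\,v^2\big)\le0.$$
For $n=2$, take $v$ constant and use Gauss–Bonnet. For $n\ge3$, take the first eigenfunction of the conformal Laplacian $-4\frac{n-1}{n-2}\Delta+\mathrm{Sc}$. Its eigenvalue is nonpositive because $\mathbb T^n$ has no metric of positive scalar curvature [GL].

Let $H=\operatorname{tr}\mathrm{II}$. Integrating $\Delta\frac12|f|^2=n+\langle H,f\rangle$ against $v^2$ gives
$$n=-\int\langle vH+2\nabla v,\ vf\rangle.$$
We have $|f|\le1$, $H\perp\nabla v$ and $\mathrm{Sc}=|H|^2-|\mathrm{II}|_{HS}^2$. So by Cauchy–Schwarz,
$$n^2\le\int\big(v^2|H|^2+4|\nabla v|^2\big)\le\int v^2|\mathrm{II}|_{HS}^2.\qquad\square$$

In codimension $k$ we have $|\mathrm{II}|^2_{HS}\le kn\,\kappa(f)^2$, since the shape operator of each unit normal has norm at most $\kappa(f)$. This proves the lower bound in Theorem 3.

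**Proof of Theorem 4.** Work at a point where $\tau=|\mathrm{II}|_{HS}^2\ge n^2$, in an orthonormal frame. Put $Q_{abcd}=\langle\mathrm{II}_{ab},\mathrm{II}_{cd}\rangle$. By flatness and the Gauss equation, $Q$ is totally symmetric. So the matrix $P_{cd}=\sum_aQ_{aacd}$ has trace $\tau$.

Write $\kappa=\kappa(f)$. From $|\mathrm{II}(u,w)|\le\kappa|u||w|$ we get
$$|Q(u,u,u,\cdot)|^2\le\kappa^2|u|^2\,Q(u,u,u,u).$$
Average over a standard Gaussian vector $u$. Wick's formula gives
$$6|Q|_{HS}^2+9|P|_{HS}^2\le3(n+4)\kappa^2\tau.$$
We have $|P|_{HS}^2\ge\tau^2/n$. Also, $Q$ is the Gram matrix of the vectors $\mathrm{II}_{ab}$, so it has trace $\tau$ and rank at most $k$. Thus $|Q|_{HS}^2\ge\tau^2/k$, and
$$\kappa^2\ge\frac{\tau}{n+4}\Big(\frac3n+\frac2k\Big)\ge\frac n{n+4}\Big(3+\frac{2n}k\Big).$$
If $\kappa^2\le3$, this gives $2n^2/k\le12$. $\square$

## 3. Rolling up Euclidean space in linear dimension

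**Proposition 6.** *Let $0<\varepsilon\le1$, $m\ge1$ and $q\ge C\varepsilon^{-2}\log(2/\varepsilon)\,m$. There is a smooth map $\Psi\colon\mathbb R^m\to B^q$ such that, at every point and for every unit vector $u$,*
$$1\le|\partial_u\Psi|\le1+\varepsilon,\qquad|\partial_u^2\Psi|\le\sqrt3+\varepsilon,\qquad|\partial_u^3\Psi|\le5.$$

Throughout this section $d=m+1$ and $\eta=c_0\varepsilon$, where $c_0$ is a sufficiently small absolute constant.

We use three standard facts about a standard Gaussian vector $g$ and a matrix $G$ with $q$ independent standard Gaussian rows.

- **Sudakov–Fernique** [V, Thm. 7.2.11]. If centered Gaussian processes satisfy $\mathbb E(X_s-X_t)^2\le\mathbb E(Y_s-Y_t)^2$ for all $s,t$, then $\mathbb E\sup X_t\le\mathbb E\sup Y_t$.
- **Matrix deviation** [V, Thm. 9.1.1]. For any bounded set $V$,
$$\mathbb E\sup_{v\in V}\big||Gv|-\sqrt q\,|v|\big|\le C\,\mathbb E\sup_{v\in V}|\langle g,v\rangle|.$$
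- **Concentration** [BLM, Thm. 5.6]. If $Y$ is an $L$-Lipschitz function of $g$, then $\mathbb P(Y\ge\mathbb EY+t)\le e^{-t^2/(2L^2)}$ for $t>0$.

### 3.1. The random map

Define a smooth map $\Phi\colon\mathbb R^d\to\ell^2$, with coordinates indexed by multi-indices $\mu$, by
$$\Phi(x)=e^{-|x|^2/2}\big(x^\mu/\sqrt{\mu!}\big)_\mu .$$
Then $\langle\Phi(x),\Phi(y)\rangle=e^{-|x-y|^2/2}$. Differentiating this identity shows that, for unit $u$,
$$|\partial_u^j\Phi|=\sigma_j,\qquad(\sigma_0,\sigma_1,\sigma_2,\sigma_3)=(1,1,\sqrt3,\sqrt{15}).$$
Every directional derivative of the kernel equals the kernel times a polynomial in the inner products of $x-y$ and the directions. The polynomial does not depend on $d$. Hence, for unit directions and $0\le i,j\le4$,
$$\big|\langle\partial_{u_1}\cdots\partial_{u_i}\Phi(x),\ \partial_{v_1}\cdots\partial_{v_j}\Phi(y)\rangle\big|\le Ce^{-|x-y|}.\tag3$$

Let $G$ be a $q\times\infty$ matrix of independent standard Gaussians, and set $F=q^{-1/2}G\Phi$. Almost surely the defining series converges locally uniformly together with all its derivatives. Put
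$$Z(x)=\max_{0\le j\le3}\ \max_{|u|=1}\big||\partial_u^jF(x)|-\sigma_j\big|.$$
Call $x$ *bad* if $Z(x)>\eta$.

**Lemma 7.** *Let $q\ge Cd/\eta^2$. Suppose that $p_1,\dots,p_s\in\mathbb R^d$ satisfy $\sum_be^{-|p_a-p_b|}\le2$ for every $a$. Then the probability that every closed ball $B(p_a,1)$ contains a bad point is at most $\exp(-c\eta^2qs)$.*

*Proof.* Let $V_a=\{\partial_u^j\Phi(x):x\in B(p_a,1),\ |u|=1,\ 0\le j\le3\}$, and put
$$Y_a=\sup_{B(p_a,1)}Z=\sup_{v\in V_a}\big|q^{-1/2}|Gv|-|v|\big|.$$
We bound $\mathbb P(\sum_aY_a>s\eta)$. By continuity and monotone convergence, it suffices to do this with the suprema restricted to arbitrary finite subsets of the $V_a$. So the finite-dimensional facts above apply.

By (3), each map $(x,u)\mapsto\partial^j_u\Phi(x)$, $j\le3$, is $C$-Lipschitz on $B(p_a,1)\times B^d$. Compare $\langle g,\partial_u^j\Phi(x)\rangle$ with $C\langle g',(x-p_a,u)\rangle$, where $g'$ is a standard Gaussian vector in $\mathbb R^{2d}$. Sudakov–Fernique, together with $|v|\le\sqrt{15}$ on $V_a$, gives $\mathbb E\sup_{V_a}|\langle g,v\rangle|\le C\sqrt d$. Matrix deviation then gives
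$$\mathbb EY_a\le C\sqrt{d/q}\le\eta/2.$$

Now choose any vectors $v_a\in V_a$. By (3) and the hypothesis, their Gram matrix has absolute row sums at most $C$, and hence operator norm at most $C$. So for any matrix $M$,
$$\sum_a|Mv_a|\le\sqrt s\,\Big(\sum_a|Mv_a|^2\Big)^{1/2}\le C\sqrt s\,|M|_{HS}.$$
Therefore $\sum_aY_a$ is a $C\sqrt{s/q}$-Lipschitz function of $G$. Its mean is at most $s\eta/2$. Apply concentration with $t=s\eta/2$. $\square$

### 3.2. The bad set is sparse

Set $\ell=1000/\eta$, $r_0=1$ and $r_{i+1}=2^i\ell\,r_i$. Fix an integer $I\ge1$. Let $\Sigma_0$ be the set of bad points in $B(0,r_I)$, and define
$$\Sigma_{i+1}=\{x\in\Sigma_i:\ 10r_i\le|x-x'|\le r_{i+1}\text{ for some }x'\in\Sigma_i\}.$$

**Lemma 8.** *If $q\ge Cd\,\eta^{-2}\log\ell$, then for every $I$ the set $\Sigma_I$ is empty with positive probability.*

*Proof.* To each $x\in\Sigma_i$ we attach a list $W_i(x)$ of $2^i$ bad points, beginning with $x$. Let $W_0(x)=(x)$. Let $W_{i+1}(x)$ be $W_i(x)$ followed by $W_i(x')$, with $x'$ as in the definition of $\Sigma_{i+1}$.

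All entries of $W_i(x)$ lie within $r_1+\dots+r_i\le2r_i$ of $x$. So the two halves of $W_{i+1}(x)$ are at distance at least $6r_i$ from each other.

Fix a maximal $1$-separated set $\mathcal N\subset\mathbb R^d$. If $x\in\Sigma_I$, replace each entry of $W_I(x)$ by a point of $\mathcal N$ within distance $1$. We obtain a list $p_1,\dots,p_{2^I}$ in $\mathcal N$ such that every $B(p_a,1)$ contains a bad point. The list has these properties:

- $|p_1|\le r_I+1$.
- In each dyadic block of length $2^i$, $1\le i\le I$, the first entries of the two halves are within $r_i+2$ of each other.
- In each such block, the two halves are at distance at least $4r_{i-1}$ from each other.

The third property gives $\sum_be^{-|p_a-p_b|}\le1+\sum_{i\ge0}2^ie^{-4r_i}\le2$. So Lemma 7 applies to every list with these properties.

By volume comparison, a ball of radius $r+2$, with $r\ge1$, contains at most $(7r)^d$ points of $\mathcal N$. By the first two properties, the logarithm of the number of lists is at most
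$$d\log(7r_I)+d\sum_{i=1}^I2^{I-i}\log(7r_i)\le Cd\,2^I\log\ell.$$
Here we used $\log r_i\le i\log\ell+i^2$. Thus $\Sigma_I$ is empty outside an event of probability at most
$$\exp\big(2^I(Cd\log\ell-c\eta^2q)\big)<1.\qquad\square$$

### 3.3. Avoiding the bad set

Write points of $\mathbb R^d$ as $(y,t)\in\mathbb R^m\times\mathbb R$.

**Lemma 9.** *If $\Sigma_I=\varnothing$, there is a smooth function $\varphi\colon\mathbb R^m\to[0,r_I/2]$ whose graph misses $\Sigma_0$ and which satisfies $\|D^j\varphi\|\le C\eta$ for $j=1,2,3$.*

*Proof.* Starting from $\varphi_I=0$, we construct $\varphi_{I-1},\dots,\varphi_0$ such that
$$|t-\varphi_i(y)|>r_i\quad\text{for all }(y,t)\in\Sigma_i,\tag4$$
$$0\le\varphi_i-\varphi_{i+1}\le30r_i,\qquad\|D^j(\varphi_i-\varphi_{i+1})\|\le C2^{-i}\eta\quad(j=1,2,3).\tag5$$
Then $\varphi=\varphi_0$ has the required properties. Condition (4) is vacuous for $i=I$. Since $\eta$ is small, (5) makes every $\varphi_i$ $1$-Lipschitz.

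Suppose $\varphi_{i+1}$ has been constructed. Let
$$T=\{(y,t)\in\Sigma_i:|t-\varphi_{i+1}(y)|\le r_i\}.$$
By (4) for $i+1$, the set $T$ is disjoint from $\Sigma_{i+1}$. Hence
$$p\in T,\quad x\in\Sigma_i,\quad|x-p|\le r_{i+1}\quad\Longrightarrow\quad|x-p|<10r_i.\tag6$$

Choose a maximal subset $T'\subset T$ with mutual distances at least $10r_i$. It is finite, and by (6) its mutual distances exceed $r_{i+1}$. Write $y_p$ for the horizontal coordinate of $p$. For $p,p'\in T'$ we have $|p-p'|\le2|y_p-y_{p'}|+2r_i$. So the closed balls $B(y_p,r_{i+1}/6)$, $p\in T'$, are pairwise disjoint.

Fix a smooth $\beta\colon\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1,\infty)$. Put
$$\varphi_i(y)=\varphi_{i+1}(y)+30r_i\sum_{p\in T'}\beta\big(36|y-y_p|^2/r_{i+1}^2\big).$$
The first three derivatives of $y\mapsto\beta(|y|^2)$ have operator norms bounded independently of $m$. Since the summands have disjoint supports, (5) follows.

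To prove (4), suppose that $x=(y,t)\in\Sigma_i$ and $|t-\varphi_i(y)|\le r_i$. If $y$ lies in none of the balls, then $x\in T$. By maximality, $x$ is then within $10r_i$ of $T'$, which puts $y$ in one of the balls. So in any case $|y-y_p|\le r_{i+1}/6$ for some $p\in T'$.

We have $|t-\varphi_{i+1}(y)|\le31r_i$, and therefore
$$|x-p|\le2|y-y_p|+32r_i\le r_{i+1}.$$
By (6), $|x-p|<10r_i$. This implies both $\varphi_i(y)=\varphi_{i+1}(y)+30r_i$ and $|t-\varphi_{i+1}(y)|\le21r_i$. Thus $|t-\varphi_i(y)|\ge9r_i$, a contradiction. $\square$

### 3.4. Proofs of Proposition 6 and Theorem 2

For each $I$, choose a realization of $F$ with $\Sigma_I=\varnothing$, and choose $\varphi$ as in Lemma 9. For $|y|\le r_I/2$, the point $(y,\varphi(y))$ lies in $B(0,r_I)$ and is not bad. By the chain rule, $\Psi_I(y)=F(y,\varphi(y))$ satisfies
$$\big||\partial_u^j\Psi_I(y)|-\sigma_j\big|\le C\eta\qquad(0\le j\le3,\ |u|=1,\ |y|\le r_I/2).$$

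Convolve $\Psi_I$ with a fixed smooth probability density supported in $B(0,\eta)$. On $B(0,r_I/2-1)$, the upper bounds $|\partial_u^j\Psi_I|\le\sigma_j+C\eta$ persist by convexity. The lower bound $|\partial_u\Psi_I|\ge1-C\eta$ persists with a larger $C$, because second derivatives are bounded.

On these balls, each derivative of the convolved maps is bounded uniformly in $I$. So a subsequence converges in $C^\infty_{\rm loc}$ to a map on $\mathbb R^m$ with the same bounds. Rescaling the source and the target by factors $1+O(\eta)$ gives Proposition 6, provided $c_0$ is small enough. $\square$

For Theorem 2, immerse $X$ in $\mathbb R^{2n}$. Apply Proposition 6 with $m=2n$, $q=N$ and $\varepsilon/2$ in place of $\varepsilon$. By (2) we obtain an immersion into $B^N$ with curvature strictly less than $\sqrt3+\varepsilon$. Since $N\ge2n+1$, a $C^2$-small perturbation followed by a slight rescaling makes it an embedding into $B^N$ with the same bound. $\square$

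For the rest of the paper, fix an absolute integer $K$ such that Proposition 6 applies with $\varepsilon=1$ whenever $q\ge Km$. Writing $A(z)=d\Psi_z$, we then have
$$|u|\le|A(z)u|\le2|u|,\qquad\|DA\|\le3,\qquad\|D^2A\|\le C.\tag7$$

## 4. The upper bound in Theorem 3

**Lemma 10.** *There is an absolute constant $\Lambda\ge2$ with the following property. If $p\ge1$ and $1\le m\le\max(1,p/K)$, there is a smooth map $\Theta\colon\mathbb R^m\times B^p\to B^{m+p}$ with*
$$\Lambda^{-1}|v|\le|d\Theta(v)|\le\Lambda|v|,\qquad\|D^2\Theta\|\le\Lambda.$$

*Proof.* If $m=1$, take
$$3\Theta(z,w)=\big((2+w_1)\cos z,\ (2+w_1)\sin z,\ w_2,\dots,w_p\big).$$
Otherwise $p\ge Km$. Take $\Psi\colon\mathbb R^m\to B^p$ satisfying (7), and put
$$3\Theta(z,w)=\big(\Psi(z)+\tfrac16w,\ \tfrac16A(z)^*w\big)\in\mathbb R^p\times\mathbb R^m.$$
The image of $\Theta$ lies in the unit ball, and the upper bounds follow from (7).

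For the lower bound, let $(a,b)=3\,d\Theta(u,v)$. Then
$$|A^*a-b|=\big|A^*Au-\tfrac16(\partial_uA)^*w\big|\ge\tfrac12|u|,\qquad v=6(a-Au).$$
Hence $|(u,v)|\le C|(a,b)|$. $\square$

Let $n,k\ge1$. Define $p_0=k$ and
$$p_{i+1}=\min\big(n+k,\ p_i+\max(1,\lfloor p_i/K\rfloor)\big).$$
Before the last step, $p_{i+1}\ge(1+\frac1{2K})p_i$. So the sequence reaches $n+k$ after $s\le C\log(2+n/k)$ steps.

Define $\Xi_i\colon\mathbb R^{p_i-k}\to B^{p_i}$ by $\Xi_0=0$ and
$$\Xi_{i+1}(z,y)=\Theta_i(z,\Xi_i(y)),$$
where $\Theta_i$ comes from Lemma 10 with $p=p_i$ and $m=p_{i+1}-p_i$. By induction,
$$\Lambda^{-i}|u|\le|d\Xi_i(u)|\le\Lambda^i|u|,\qquad\|D^2\Xi_i\|\le\Lambda^{2i}.$$

The map $y\mapsto\Xi_s(\Lambda^sy)$ from $\mathbb R^n$ to $B^{n+k}$ is length-nondecreasing and has bounded differential. Its second derivative has norm at most $\Lambda^{4s}\le(2+n/k)^C$. This bounds $\mathcal D(n,n+k)$.

If $X$ immerses in $\mathbb R^{n+1}$ and $k\ge2$, use the same construction with $(n+1,k-1)$ in place of $(n,k)$, and apply (2). Since $2+\frac{n+1}{k-1}\le(2+n/k)^2$, Theorem 3 follows. $\square$

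## 5. Proof of Theorem 1

Let $\nu$ be the normal bundle of $f$. We cut $f$ into boundedly many pieces and replace each piece by a rapid twist of small amplitude in normal directions.

### Step 1: the twisting map

If $k\ge2K$, put $m=\lfloor k/(2K)\rfloor$ and $q=Km$, and take $\Psi$ as in (7). Otherwise put $m=1$, $q=2$ and $\Psi(z)=(\cos z,\sin z)$, which also satisfies (7). In both cases
$$m\ge\frac k{4K},\qquad k-q+1\ge\frac k2.$$

Translate $\Psi$ so that $\Psi(0)=0$. Then $|\Psi|\le2$. Let $A^+=(A^*A)^{-1}A^*$. By (7), $A^+$ and its first two derivatives have norm at most $C$.

### Step 2: cutting $f$ into pieces

Triangulate $X$. Split $\{0,\dots,n\}$ into $\lceil(n+1)/(k-q+1)\rceil$ groups, each of size at most $k-q+1$. For each group, consider the barycenters of the simplices whose dimension lies in that group. Let $U$ be the union of their open stars in the barycentric subdivision.

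These open sets cover $X$. Each $U$ deformation retracts onto the subcomplex spanned by its barycenters, which has dimension at most $k-q$. The Stiefel manifold of orthonormal $q$-frames in $\mathbb R^k$ is $(k-q-1)$-connected. So $\nu|_U$ has $q$ orthonormal sections, which we may take to be smooth.

Take a partition of unity subordinate to this cover, and split the coordinates of $\mathbb R^N$ into $\lceil N/m\rceil$ blocks of size at most $m$. This gives
$$-f=\sum_{j=1}^JP_j\xi_j,\qquad J\le C(N/k)^2.\tag8$$
Here each $P_j\colon\mathbb R^m\to\mathbb R^N$ is linear of norm at most $1$. Each $\xi_j\colon X\to\mathbb R^m$ is smooth and supported in one set of the cover.

Cutting off the frames, we obtain smooth bundle maps $\iota_j\colon X\times\mathbb R^q\to\nu$ of norm at most $1$ that are isometric near $\operatorname{supp}\xi_j$.

Let $t\in[0,1]$ be the homotopy parameter. Everything below depends smoothly on $t$, and all estimates are uniform in $t$. Put
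$$\omega=J2^{J+2},\qquad\psi_j=t\omega\xi_j,\qquad S_j=d\psi_j.$$
For $0\le j\le J$, define a Riemannian metric on $X$ by
$$|u|_j^2=|df(u)|^2+\sum_{i\le j}|S_iu|^2.$$
Let $E_j$ be the bundle $TX\oplus\nu$ with squared norm $|u|_j^2+|w|^2$.

### Step 3: transporting the normal directions

Let $S_j^*$ be the adjoint of $S_j$ with respect to $|\cdot|_{j-1}$, and let $R_j=(\mathrm{Id}+S_jS_j^*)^{-1/2}$. Consider
$$O_j(u,a)=(u-S_j^*R_ja,\ S_ju+R_ja).$$
This is an isometry from $(TX,|\cdot|_j)\oplus\mathbb R^m$ to $(TX,|\cdot|_{j-1})\oplus\mathbb R^m$. Indeed, $(u,S_ju)$ and $(-S_j^*R_ja,R_ja)$ are orthogonal, with norms $|u|_j$ and $|a|$.

For $x\in X$ and $z\in\mathbb R^m$, define a linear map $M_j(x,z)\colon E_{j,x}\to E_{j-1,x}$ as follows. Given $(u,w)$, put $a=A^+(z)\iota_j^*w$ and $(u',a')=O_j(u,a)$, and set
$$M_j(x,z)(u,w)=\big(u',\ w+\iota_jA(z)(a'-a)\big).$$
This map is smooth in $(x,z)$, and its first two $z$-derivatives have norm at most $C$. We claim that
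$$M_j(u,0)=(u,\ \iota_jA(z)S_ju),\qquad\tfrac12|e|\le|M_je|\le2|e|\quad(e\in E_j).\tag9$$

The first identity is immediate. Outside $\operatorname{supp}\xi_j$, the two metrics agree and $M_j$ is the identity. On $\operatorname{supp}\xi_j$, write $w=\iota_jAa+w^\perp$, where $w^\perp$ is orthogonal to the image of $\iota_jA$. Then $M_j(u,w)=(u',\iota_jAa'+w^\perp)$. By (7), the squared norms of $(u,w)$ and of its image both lie between $1$ and $4$ times
$$|u|_j^2+|a|^2+|w^\perp|^2=|u'|_{j-1}^2+|a'|^2+|w^\perp|^2.$$
This proves (9).

The map $L_0(u,w)=df(u)+w$ is a fiberwise isometry $E_0\to\mathbb R^N$. For $\mathbf z=(z_1,\dots,z_J)\in(\mathbb R^m)^J$, put
$$L_j(x,\mathbf z)=L_0\,M_1(x,z_1)\cdots M_j(x,z_j),\qquad Y_j(x,\mathbf z)=L_{j-1}(x,\mathbf z)\big(0,\ \iota_j\Psi(z_j)\big).$$
The vector $Y_j\in\mathbb R^N$ does not depend on $z_i$ for $i>j$. It satisfies
$$|Y_j|\le2^j,\qquad\|\partial_{z_i}Y_j\|\le C2^J,\qquad\|\partial_{z_i}\partial_{z_{i'}}Y_j\|\le C2^J.\tag{10}$$
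By (9), we also have the telescoping identity
$$\partial_{z_j}Y_j\,[S_ju]=L_j(u,0)-L_{j-1}(u,0).\tag{11}$$

Finally, $Y_j$ is a polynomial in the entries of $\Psi(z_i)$, $A(z_i)$ and $A^+(z_i)$, with coefficients smooth in $(x,t)$. So its derivatives of order at most two that involve $x$ are bounded uniformly in $\mathbf z$ and $t$. These last bounds may depend on $X$, $f$ and the choices made above. They will enter only terms of size $O(\lambda^{-1})$.

### Step 4: the regular homotopy

Let $\theta=c_1J^{-2}4^{-J}$, where $c_1\le1$ is a small absolute constant. For large $\lambda$, define
$$F_t(x)=\lambda(1-t)f(x)+\sum_{j=1}^J\theta^j\,Y_j(x,\mathbf z(x)),\qquad z_i(x)=\lambda\theta^{-i}\psi_i(x).$$
Since $\Psi(0)=0$, we have $F_0=\lambda f$. By (10), $|F_1|\le\sum_{j\ge1}(2\theta)^j\le1$.

Let $|u|_J=1$, so that $|S_iu|\le1$ for all $i$. By (8), $-t\,df(u)=\omega^{-1}\sum_jP_jS_ju$. Summing (11) over $j$ therefore gives
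$$\lambda^{-1}dF_t(u)=L_J(u,0)+\frac1\omega\sum_jP_jS_ju+\sum_{i<j}\theta^{j-i}\,\partial_{z_i}Y_j[S_iu]+O(\lambda^{-1}).$$
The first term has norm at least $2^{-J}$, by (9). The second has norm at most $J/\omega=2^{-J-2}$. The third has norm at most $CJ^22^J\theta$, which is at most $2^{-J-2}$ when $c_1$ is small. Hence, for large $\lambda$ and all $t\in[0,1]$,
$$|dF_t(u)|\ge2^{-J-2}\lambda.\tag{12}$$
So $F_t$ is a regular homotopy. Its initial map $\lambda f$ is regularly homotopic to $f$ by scaling.

Now let $t=1$, and let $\gamma$ be a unit-speed geodesic of $|\cdot|_J$. Then
$$\lambda^{-2}(F_1\circ\gamma)''=\sum_j\ \sum_{i,i'\le j}\theta^{j-i-i'}\,\partial_{z_i}\partial_{z_{i'}}Y_j[S_i\gamma',S_{i'}\gamma']+O(\lambda^{-1}).$$
By (10), this has norm at most $CJ^32^J\theta^{-J}$ for large $\lambda$. Combining this with (12) and (1), we obtain
$$\kappa(F_1)\le CJ^38^J\theta^{-J}\le\exp(CJ^2)\le\exp\big(C(N/k)^4\big).$$
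The immersion $F=F_1$ proves Theorem 1. $\square$
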